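\documentclass[twoside,10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem*{mainA}{Theorem A}
\newtheorem*{mainB}{Theorem B}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\M{{\mathcal M}}
\def\A{{\mathcal A}}
\def\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cost}{cost}

\begin{document}

\title[Integrable cocycles and orbit equivalence]{Integrable cocycles and orbit equivalence for minimal Cantor actions of amenable groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a free minimal Cantor action of a finitely generated amenable group which is topologically orbit equivalent to a $\ZZ$-action. We show that any measurable generator of its orbits can be replaced by a minimal homeomorphism that has exactly the same orbits and cocycles with the same moments finite. We also construct one such homeomorphism whose cocycles obey, for all invariant measures at once, the bounds given by a F\o lner sequence, up to an arbitrarily slow factor. The hypothesis is verified for all free minimal Cantor actions of virtually nilpotent and of polycyclic groups.
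\end{abstract}

\section{Introduction}

Two actions on the Cantor set are {\it orbit equivalent} when a homeomorphism carries the orbits of one onto the orbits of the other. Giordano, Putnam and Skau classified the minimal $\ZZ$-actions up to this relation \cite{GPS}, and with Matui they proved that minimal $\ZZ^k$-actions give no new class \cite{GMPS2}. Whether this extends to amenable groups is one of the questions behind the work of Cortez and Petite on Toeplitz subshifts \cite{CP}. For free minimal actions of an arbitrary amenable group, Glasner and Liu recently obtained a minimal homeomorphism with the same invariant measures \cite{GL}, and Elliott and Niu an orbit equivalence outside sets that are null for every invariant measure \cite{EN}.

These results do not say how far the new transformation moves a point, nor how long it needs to reach a neighbor of that point. In ergodic theory, where an orbit equivalence with $\ZZ$ always exists \cite{OW}, the size of these two cocycles carries geometric and entropic information (see \cite{DKLT,Es,KL}). In this paper we prove that requiring a homeomorphism, and equality of {\it all} the orbits, costs nothing in integrability.

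Let $G$ be an infinite amenable group with a finite symmetric generating set $\Sigma$, acting freely on $X$. On each orbit we put $d(x,gx)=|g|$, the word length of $g$. If $S$ is a bijection with the same orbits, we put $d_S(x,S^nx)=|n|$. A function $\varphi:[0,\infty)\to[0,\infty)$ is {\it moderate} if it is nondecreasing and $\varphi(2t)/(1+\varphi(t))$ is bounded, as are the powers of $t$ and of $\log(1+t)$. Our first theorem passes from the measurable to the topological setting.

\begin{mainA}
Let $(X,G)$ be a free minimal Cantor system which is orbit equivalent to a $\ZZ$-action, let $\mu$ be an invariant probability measure, and let $\varphi,\psi$ be moderate. Suppose that a measurable automorphism $S$ has $\mu$-almost everywhere the same orbits as $G$, and that
\begin{equation}\label{cost}
\int\Big(\varphi(d(x,Sx))+\sum_{s\in\Sigma}\psi(d_S(x,sx))\Big)\,d\mu(x)<\infty .
\end{equation}
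Then for every $\eps>0$ there is a minimal homeomorphism $T$ of $X$ which has exactly the orbits of $G$, satisfies (\ref{cost}) in place of $S$, and has the same first return map as $S$ on a set of measure at least $1-\eps$.
\end{mainA}

The hypothesis holds for $G=\ZZ^k$ by \cite{GMPS2}. We check it below for every free minimal Cantor action of a virtually nilpotent or polycyclic group, so in particular for the free Toeplitz subshifts over these groups.

The closest earlier statement is the orbit realization theorem of Ormes \cite{Or} for $G=\ZZ$. It prescribes $T$ up to measurable isomorphism, but gives no bound on the cocycles. Our approach goes instead through absorption, as in \cite{GMPS1,Ma,GMPS2}. We approximate $S$ by an ordered sequence of clopen tilings, whose union misses only a null set of orbits, and we recover these orbits by a change of coordinates. The main point is that this change of coordinates can be made to move almost every point inside its own orbit, by a distance whose tail is as small as one wishes.

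The same method gives estimates which hold for all the invariant measures simultaneously. A finite set $F\subseteq G$ is {\it $\eps$-F\o lner} if it is nonempty and at most $\eps|F|$ pairs $(g,s)\in F\times\Sigma$ satisfy $sg\notin F$. We write $\diam F=\max_{g,h\in F}|gh^{-1}|$.

\begin{mainB}
Let $(X,G)$ be a free minimal Cantor system which is orbit equivalent to a $\ZZ$-action. Let $F_n\subseteq G$ be $2^{-n}$-F\o lner, and let $\omega_n\to\infty$. There is a minimal homeomorphism $T$ of $X$, with exactly the orbits of $G$, such that for all large $n$, every $s\in\Sigma$ and every invariant probability measure $\mu$,
\[
\mu\{x: d_T(x,sx)>\omega_n|F_n|\}\le\frac{\omega_n}{2^n},\qquad
\mu\{x: d(x,Tx)>\diam F_n+\omega_n\}\le\frac{\omega_n}{2^n}.
\]
\end{mainB}

If $G$ has polynomial growth of degree $k$, this puts $d_T(x,sx)$ in $L^p$ for every $p<1/k$. By the monotonicity of the isoperimetric profile \cite[Theorem 1.1]{DKLT}, the exponent $1/k$ cannot be increased, even for a single measure and a measurable $T$. For $G=\ZZ^k$ it follows that the homeomorphism of \cite{GMPS2} can be chosen to preserve the entropy of every invariant measure.

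We do not decide whether every free minimal Cantor action of an amenable group is orbit equivalent to a $\ZZ$-action. For this reason it remains a hypothesis in both theorems.

Section 2 fixes the vocabulary. In Section 3 we code the orbits of an action of finite dimension by tail equivalence. Section 4 contains the absorption theorem with prescribed displacement. In Section 5 we construct the sequences of tilings to which it is applied, and Section 6 derives Theorems A and B and their consequences.

\section{Basic definitions and background}

Throughout, $G$ is an infinite amenable group generated by $\Sigma$, the ball of radius $r$ in $G$ is $B_r$, and $G$ acts freely and minimally on a Cantor set $X$. The orbit relation is $R$, and $\M$ is the set of invariant probability measures. Distances and diameters refer to $d$. We use the word {\it mesh} for sizes measured in a fixed metric of $X$.

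\subsection{Null sets and small maps.}
For a Borel set $A$ we put $\|A\|=\sup_{\mu\in\M}\mu(A)$. The set $A$ is {\it null} if $\|A\|=0$, and ``almost everywhere'' refers to such sets unless a measure is named. The $R$-saturation of a null set is null. A closed null set is {\it thin}. By Dini's theorem, it has clopen neighborhoods of arbitrarily small norm.

For an equivalence relation $E$ we write $E[x]$ for a class, $E[A]$ for a saturation, $E|A$ for a restriction, $h(E)$ for $(h\times h)(E)$, and $E\vee E'$ for the relation generated by $E$ and $E'$.

\begin{definition}
Let $\eps:\{1,2,\dots\}\to(0,\infty)$. A Borel map $u:X\to X$ is $\eps$-small if, outside a null set, it is injective and satisfies $u(x)\in R[x]$, and if
\[
\|\{x:d(x,u(x))\ge r\}\|\le\eps(r)\quad\mbox{for every } r\ge1.
\]
\end{definition}

Such a map is a piecewise translation, so it preserves every $\mu\in\M$. If $u$ and $v$ are $\eps'$-small, where $\eps'(r)=\frac12\min_{i\le 2r}\eps(i)$, then $u\circ v$ is $\eps$-small.

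\subsection{Tilings.}
A map of $X$ is {\it local} if it has the form $x\mapsto\gamma(x)x$ with $\gamma:X\to G$ locally constant. A {\it tiling} is an equivalence relation $E\subseteq R$ such that $\{g:(x,gx)\in E\}$ is finite and locally constant in $x$. Its {\it boundary} is the clopen set
\[
\partial E=\{x:(x,sx)\notin E\mbox{ for some }s\in\Sigma\}.
\]
For $\mu\in\M$ and a Borel set $A$, invariance gives
\begin{equation}\label{transport}
\mu(A)=\int\frac{|A\cap E[x]|}{|E[x]|}\,d\mu(x).
\end{equation}

A tiling is {\it ordered} if each class carries a linear order, and $\{g:gx\in E[x],\ x<gx\}$ is locally constant in $x$. An ordered tiling $E'\supseteq E$ {\it extends} $E$ if every $E$-class is an interval of an $E'$-class and has the induced order. By freeness, some clopen partition separates the points of each class of a given tiling. Numbering its atoms shows that every tiling can be ordered, and that an order on $E$ extends to any tiling $E'\supseteq E$.

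We will often make a finite choice in each class of an ordered tiling. Such a choice is always understood to depend only on the order, the group elements joining the points, and finitely many given locally constant data. It is then locally constant.

If $E$ is ordered, let $p_E(x)$ be the first point of $E[x]$. For any tiling $P$,
\[
P^E=\{(x,y):(p_E(x),p_E(y))\in P\}
\]
is a tiling which contains $E$.

A {\it Kakutani-Rokhlin partition} for $E$ is a finite clopen partition $\A$ with the following property: for any atoms $a,b$, the set $E\cap(a\times b)$ is empty or is the graph of a homeomorphism from $a$ onto $b$. Distinct points of an atom are then never $E$-related. Every clopen partition can be refined to such a partition.

\subsection{F\o lner filtrations.}
The notion of $\eps$-F\o lner set carries over to finite subsets of an orbit. A disjoint union of $\eps$-F\o lner sets is $\eps$-F\o lner, and such a set has at least $1/\eps$ points. If all the classes of $E$ are $\eps$-F\o lner, we call $E$ an {\it $\eps$-F\o lner tiling}. In that case $\|\partial E\|\le\eps$ by (\ref{transport}).

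\begin{theorem}[\cite{GL}, Theorem E, with \cite{Ke}, Theorem 10.2]\label{GL}
A free action of a countably infinite amenable group on the Cantor set is almost finite. In particular, $\eps$-F\o lner tilings exist for every $\eps>0$.
\end{theorem}

\begin{lemma}\label{coarse}
For every $\eps>0$, every tiling $E$ is contained in an $\eps$-F\o lner tiling.
\end{lemma}

\begin{proof}
Order $E$, and let $r$ bound the diameters of its classes. Take a $\delta$-F\o lner tiling $P$. For a class $D$ of $P$, the sets $D$ and $p_E^{-1}(D)$ differ only within distance $r$ of $D\cap\partial P$, hence in at most $|B_r|\delta|D|$ points. So $P^E$ is $\eps$-F\o lner when $\delta$ is small.
\end{proof}

\begin{definition}
A F\o lner filtration is a sequence $(K_n)_{n\ge0}$ of ordered tilings, each extending the previous one, such that $K_0$ is equality and, for every $\eps>0$, $K_n$ is $\eps$-F\o lner for all large $n$. We write $K=\bigcup_nK_n$.
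\end{definition}

\begin{lemma}\label{basic}
Let $(K_n)$ be a F\o lner filtration.
\begin{enumerate}
\item If $C$ is clopen and $\|C\|<\eta$, then for large $n$ every $K_n$-class $D$ satisfies $|D\cap C|<\eta|D|$. If $C$ is clopen and nonempty, then for large $n$ every $K_n$-class meets $C$.
\item The set $\partial K=\bigcap_n\partial K_n$ is thin, and $R=K\vee R|\partial K$.
\item For almost every $x$, the class $K[x]$ equals $R[x]$ and is ordered like $\ZZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any weak limit of uniform measures on $K_n$-classes, as $n\to\infty$, is invariant, and so has full support by minimality. This gives (1). We have $\|\partial K_n\|\to0$, and $(x,sx)\notin K$ forces $x,sx\in\partial K$. This gives (2). By (\ref{transport}), the points which are first or last in their $K_n$-class for every $n$ form a null set. Removing the $R$-saturation of this set and of $\partial K$ gives (3).
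\end{proof}

We denote by $V$ the successor map of the order on $K$. It is defined almost everywhere.

\subsection{Codings.}
Let $E_0$ be the relation of eventual equality on $\{0,1\}^\NN$. A {\it coding} of an equivalence relation $Q$ on a compact space $Y$ is a continuous injection $\kappa:Y\to\{0,1\}^\NN$ such that $(x,y)\in Q$ if and only if $(\kappa(x),\kappa(y))\in E_0$. The existence of a coding passes to closed subsets, and it is invariant under orbit equivalence.

\section{Codings for actions of finite dimension.}

We say that the action has {\it finite dimension} if there is $q$ with the following property. For every $r$ there are a tiling and a locally constant coloring of $X$ with $q$ colors, constant on each class, such that distinct classes of the same color are at distance more than $r$. For free Cantor actions this is finite dynamic asymptotic dimension: from a clopen cover witnessing the latter, pass to a clopen partition and take as classes the $r$-connected components of its members.

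Free Cantor actions of polycyclic groups have finite dynamic asymptotic dimension by \cite{CJMST}. When $G$ has polynomial growth, and in particular when $G=\ZZ$, there is a direct argument. A greedy choice along a fine clopen partition yields a clopen set which is maximal $r$-separated in each orbit. Attach every point to a center in this set at distance at most $r$. The number of centers within $3r$ of a given center is bounded independently of $r$, so a second greedy choice colors them as required.

The next proof adapts the orthogonal markers of Gao and Jackson \cite{GJ}; see also \cite{CJMST}.

\begin{proposition}\label{coding}
If the action has finite dimension, then $R$ has a coding. In particular, $R$ has a coding whenever $(X,G)$ is orbit equivalent to a $\ZZ$-action.
\end{proposition}

\begin{proof}
{\it Step 1.} We construct local maps $\pi_n$ such that, for every $x$ and $s\in\Sigma$, we have $\pi_n(x)\ne\pi_n(sx)$ for at most $q$ values of $n$.

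Put $t_1=1$. Given $t_m$, let $r_m=2(3q+1)t_m$, and let $P_m$ be an ordered, colored tiling as above for $r=r_m$. Let $M_m$ bound the diameters of its classes, and put $t_{m+1}=2M_m+r_m$.

We define local maps $f_{n,m}$ for $1\le m\le n+1$, by induction on $n$ and then by descending induction on $m$. Let $f_{n,n+1}$ be the identity. Call $n\ge m$ {\it active} at a $P_m$-class $D$ if $f_{n,m+1}$ is not constant on the ball of radius $t_{m+1}$ around the first point of $D$. Put
\[
\rho_n(D)=3t_m\min\big(q,\ |\{n':m\le n'<n,\ n'\mbox{ is active at }D\}|\big).
\]
For a point $x$, the classes $D$ with $d(x,D)\le\rho_n(D)$ have distinct colors, and $P_m[x]$ is one of them. Let $p_{n,m}(x)$ be the first point of the one with least color, and set $f_{n,m}=f_{n,m+1}\circ p_{n,m}$.

Fix $N$. We claim that, on any ball of radius $t_m$, at most $q$ of the maps $f_{n,m}$ with $m\le n\le N$ are nonconstant. This is vacuous for $m=N+1$. Assume it for $m+1$. Then at most $q+1$ indices $n\le N$ are active at a given $P_m$-class $D$, so their radii $\rho_n(D)$ differ pairwise by at least $3t_m$.

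Suppose that $f_{n,m}$ is not constant on the ball of radius $t_m$ around $x$. Then neither is $p_{n,m}$, so some class $D$ satisfies
\begin{equation}\label{near}
|d(x,D)-\rho_n(D)|\le t_m .
\end{equation}
This class lies within $r_m/2$ of $x$, and so do the classes containing the values of $p_{n,m}$ on the ball. These values are therefore within $t_{m+1}$ of the first point of $D$, and $n$ is active at $D$. At most $q$ classes lie within $r_m/2$ of $x$, and for each of them at most one active $n\le N$ satisfies (\ref{near}). This proves the claim, and we take $\pi_n=f_{n,1}$.

{\it Step 2.} Let $\pi_0$ be the identity, and write $\pi_n(x)=\gamma_n(x)x$. Let $\A_n$ be a clopen partition such that $g\A_n$ has mesh less than $1/n$ for every value $g$ of the functions $\gamma_N\gamma_n^{-1}$, $N\le n$. For $n\ge1$, let $\kappa_n(x)$ be the pair formed by $\gamma_n(x)\gamma_{n-1}(x)^{-1}$ and the atom of $\A_n$ containing $\pi_n(x)$.

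If $(x,y)\in R$, then $\pi_n(x)=\pi_n(y)$ for large $n$, and so $\kappa_n(x)=\kappa_n(y)$ for large $n$ by freeness. Conversely, suppose that $\kappa_n(x)=\kappa_n(y)$ for all $n>N$. Then $g=\gamma_N\gamma_n^{-1}$ takes the same value at $x$ and $y$, so $\pi_N(x)$ and $\pi_N(y)$ lie in one atom of $g\A_n$. As $n$ is arbitrary, $\pi_N(x)=\pi_N(y)$. Thus $(x,y)\in R$, and $x=y$ when $N=0$. Writing each $\kappa_n$ as a binary word of fixed length gives a coding.

For the last assertion, apply the first one to $\ZZ$.
\end{proof}

\section{Absorption with prescribed displacement.}

In this section $(K_n)$ is a F\o lner filtration with union $K$. All the $K$-classes are dense by Lemma \ref{basic}. Moreover, if $(x,gx)\in K$, then $(y,gy)\in K$ for every $y$ near $x$.

\subsection{Thin sets.}
The first lemma is a version of the splitting theorem of \cite{GMPS2}, for an arbitrary thin set.

\begin{lemma}\label{split}
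Let $W$ be thin. There is an increasing sequence of tilings whose union $L\subseteq K$ has dense classes, meets $W$ at most once in each class, and satisfies $K=L\vee K|W$.
\end{lemma}

\begin{proof}
We choose clopen sets $X=W_0\supseteq W_1\supseteq\cdots$ with intersection $W$, and indices $0=n_0<n_1<\cdots$, as follows. Let $c$ be the largest size of a $K_{n_j}$-class. Take $W_{j+1}$ of norm less than $1/(2c)$, and then $n_{j+1}$ so large that $|D\cap W_{j+1}|<|D|/(2c)$ for every $K_{n_{j+1}}$-class $D$. Thus $D$ contains more than $|D\cap W_{j+1}|$ classes of $K_{n_j}$ which miss $W_{j+1}$.

We construct tilings $L_j\subseteq K_{n_j}$ with two properties. A $K_{n_j}$-class which misses $W_j$ is an $L_j$-class. In a $K_{n_j}$-class which meets $W_j$, each $L_j$-class contains exactly one point of $W_j$, called the {\it head} of its points.

Let $L_0$ be equality. Given $L_j$, consider a $K_{n_{j+1}}$-class $D$ which meets $W_{j+1}$, and treat each $K_{n_j}$-class $M\subseteq D$ by one of the following rules.
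\begin{enumerate}[(a)]
\item If $M$ meets $W_{j+1}$, a point of $M$ with head $z$ receives as new head the first point of $W_{j+1}\cap K_m[z]$, where $m$ is least such that this set is nonempty.
\item If $M$ misses $W_{j+1}$, all its points receive the same new head in $D\cap W_{j+1}$. We arrange that every point of $D\cap W_{j+1}$ is used in this way at least once.
\end{enumerate}
Each point of $W_{j+1}$ is its own new head. The $L_{j+1}$-classes in $D$ are the sets of points with the same new head. Then $L_j\subseteq L_{j+1}$, and every $L_{j+1}$-class contains a $K_{n_j}$-class. So $L=\bigcup_jL_j$ has dense classes, and no two points of $W$ are $L$-related.

It remains to show that a $K_{n_j}$-class $M$ lies in one class of $L\vee K|W$. We may assume that $M$ meets $W_j$. By (a), the heads of the points of $M$ stay in $M$ at all the stages $i\ge j$ for which $M$ meets $W_i$.

If $M$ meets $W$, then $M\cap W_i=M\cap W$ for large $i$, so every point of $M$ is $L$-related to a point of $M\cap W$. Otherwise, let $i$ be the first stage with $M\cap W_i=\emptyset$. If the $K_{n_{i-1}}$-class containing $M$ misses $W_i$, it lies in one $L_i$-class. If it meets $W_i$, rule (a) applies with some $m>n_j$, and gives the same new head to all the points of $M$.
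\end{proof}

The next lemma is the usual Glimm-Effros construction.

\begin{lemma}\label{copy}
Let $B$ be thin. There is a thin set $Z$, disjoint from $K[B]$, such that $(Z,K|Z)$ is homeomorphically isomorphic to $(\{0,1\}^\NN,E_0)$.
\end{lemma}

\begin{proof}
Fix $x$ outside the null set $K[B]$, and put $U_0=X$. Given a clopen neighborhood $U_{n-1}$ of $x$, choose $g_n\ne e$ with $g_nx\in U_{n-1}\cap K[x]$. For $a\in\{0,1\}^n$ write $g_a=g_1^{a_1}\cdots g_n^{a_n}$. Every sufficiently small clopen neighborhood $U_n$ of $x$ has the following properties.
\begin{enumerate}[(i)]
\item $U_n$ and $g_nU_n$ are disjoint subsets of $U_{n-1}$, and $(y,g_ny)\in K$ for $y\in U_n$.
\item $\|U_n\|\le4^{-n}$, and the sets $g_aU_n$ have mesh less than $1/n$ and miss the closed set $K_n[B]$.
\item If $y,y'\in U_n$ and $(g_ay,g_{a'}y')\in K_n$, then $y=y'$.
\end{enumerate}
Property (iii) follows from freeness, since only finitely many group elements occur in $K_n$.

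The map $\iota(a)=\lim_ng_{a_1\cdots a_n}x$ is a continuous injection of $\{0,1\}^\NN$. By (ii), its image $Z$ is thin and misses $K[B]$. We have $\iota(a)=g_{a_1\cdots a_n}y$, where $y\in U_n$ depends only on $(a_i)_{i>n}$ and determines this tail. So $E_0$-related sequences have $K$-related images by (i), and the converse holds by (iii).
\end{proof}

\subsection{Extension of homeomorphisms.}
Without the bound on the displacement, the following lemma is a case of the refinement of Krieger's theorem \cite{Kr} due to Melleray and Robert \cite{MR}.

\begin{lemma}\label{extend}
Let $L$ be the union of an increasing sequence of tilings $L_j$, and suppose that its classes are dense. Let $W$ be a thin set meeting each $L$-class at most once, and let $\theta$ be a homeomorphism of $W$. For every positive function $\eps$, there is an $\eps$-small homeomorphism $h$ of $X$ with $h(L)=L$ and $h|_W=\theta$.
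\end{lemma}

\begin{proof}
Let $\Gamma$ be the group of local homeomorphisms $k$ of $X$ such that $(x,k(x))\in L$ for all $x$. By compactness, every tiling contained in $L$ lies in some $L_j$.

\medskip

{\it Claim.} Let $\A$ be a Kakutani-Rokhlin partition for a tiling $E\subseteq L$, and let $\A'$ be a finer clopen partition. Let $\zeta:W\to X$ be a continuous injection whose image is thin and meets each $L$-class at most once. Suppose that $\zeta(y)$ lies in the atom of $\A$ containing $y$, for all $y\in W$. Then there is $r$ such that, for every $\eta>0$, some $k\in\Gamma$ satisfies:
\begin{itemize}
\item $k(E)=E$, and $k$ preserves each atom of $\A$;
\item $k\zeta(y)$ lies in the atom of $\A'$ containing $y$, for all $y\in W$;
\item $d(x,k(x))\le r$ for all $x$, and the support of $k$ has norm less than $\eta$.
\end{itemize}

\medskip

Since the $L$-classes are dense, we can split $W$ into finitely many clopen pieces $Y_i$, each inside one atom $a_i'$ of $\A'$, and find $g_i\ne e$ such that $g_i\zeta(y)\in a_i'\cap L[\zeta(y)]$ for $y\in Y_i$. Let $a_i$ be the atom of $\A$ containing $a_i'$.

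Among the points $\zeta(y)$ and $g_i\zeta(y)$, $y\in Y_i$, those coming from different $y$ are not $L$-related. The two coming from the same $y$ are distinct points of $a_i$, so they are not $E$-related. Hence the compact sets $E[\zeta Y_i]$ and $E[g_i\zeta Y_i]$ are pairwise disjoint. For small clopen neighborhoods $N_i$ of $\zeta Y_i$, the same is true of the sets $E[N_i]$ and $E[g_iN_i]$. Moreover $N_i\cup g_iN_i\subseteq a_i$, and $(z,g_iz)\in L$ for $z\in N_i$.

For $z\in N_i$, let $k$ exchange $E[z]$ and $E[g_iz]$ by the bijection which preserves the atoms of $\A$, and let $k$ be the identity elsewhere. Its displacement is bounded independently of the $N_i$. The norm of its support tends to zero as the $N_i$ shrink, because $\zeta(W)$ is thin. This proves the claim.

We now construct $u_n\in\Gamma$, increasing tilings $E_n\subseteq L$, and successively finer Kakutani-Rokhlin partitions $\A_n$ for $E_n$, such that
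\begin{equation}\label{compatible}
u_n(y)\mbox{ and }\theta(y)\mbox{ lie in the same atom of }u_n\A_n\quad(y\in W).
\end{equation}
We start with the identity map, the equality relation and the trivial partition.

For even $n$, take $E_{n+1}=L_j\supseteq E_n$ with $j\ge n$, and a Kakutani-Rokhlin partition $\A_{n+1}$ for it, finer than $\A_n$ and of mesh less than $2^{-n}$. Apply the claim to $E_n$, $\A_n$, $\A_{n+1}$ and $\zeta=u_n^{-1}\theta$, and put $u_{n+1}=u_nk^{-1}$. For odd $n$, do the same with $u_n^{-1}$, $\theta^{-1}$, $u_n(E_n)$ and $u_n\A_n$ in place of $u_n$, $\theta$, $E_n$ and $\A_n$. This step defines $u_{n+1}^{-1}$, $u_{n+1}(E_{n+1})$ and $u_{n+1}\A_{n+1}$. In both cases (\ref{compatible}) is preserved.

For $m\ge n$ we have $u_m(E_n)=u_n(E_n)$, and $u_m(a)=u_n(a)$ for $a\in\A_n$. The meshes of $\A_n$ and of $u_n\A_n$ tend to zero. So $u_n$ and $u_n^{-1}$ converge uniformly, to a homeomorphism $h$ and its inverse. Tilings are closed in $X\times X$, hence $h(E_n)=u_n(E_n)$. Since $\bigcup_nE_n=L=\bigcup_nu_n(E_n)$, we get $h(L)=L$. By (\ref{compatible}), $h=\theta$ on $W$.

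Finally, a bound $r_n$ for the displacement of $u_{n+1}$ is known before $\eta$ is chosen. So we can require that $C_n=\{x:u_{n+1}(x)\ne u_n(x)\}$ satisfy
\begin{equation}\label{summable}
\|C_n\|\le2^{-n-1}\min\{1,\eps(1),\dots,\eps(r_n)\}.
\end{equation}
Almost every $x$ lies in finitely many of the $C_n$. If it lies in none, then $h(x)=x$. Otherwise $h(x)=u_{n+1}(x)$, where $C_n$ is the last set containing $x$. So $d(x,h(x))\ge r\ge 1$ implies $x\in C_n$ for some $n$ with $r_n\ge r$, and $h$ is $\eps$-small.
\end{proof}

\subsection{The absorption theorem.}
As in \cite{GMPS1,Ma}, we absorb a relation by finding infinitely many copies of it in $K$. Here the relation need not be \'etale.

\begin{proposition}\label{absorb}
Let $B$ be a nonempty thin set. Let $R_1,R_2$ be equivalence relations on $X$ which have codings and satisfy $R_i=K\vee R_i|B$. For every positive function $\eps$, there is an $\eps$-small homeomorphism $h$ with $h(R_1)=R_2$.
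\end{proposition}

\begin{proof}
Let $Y$ be the one-point compactification of $\{1,2,\dots\}\times B$. Let $Q$ be the relation on $Y$ given by $R_1|B$ on the odd copies and by $R_2|B$ on the even copies, with no other related pairs.

The relation $Q$ has a coding. Send the point at infinity to the zero sequence. For a point of the $j$-th copy, write in the even coordinates $j$ zeros followed by its own code, and write in the odd coordinates the indicator function of the positive multiples of $j+1$.

By Lemma \ref{copy}, there is a thin set $Z$ disjoint from $K[B]$ such that $(Z,K|Z)$ is isomorphic to $(Y,Q)$. A $K$-class which misses $B$ is a class of $R_1$ and of $R_2$. Hence, on $W=B\cup Z$, the relation $R_i|W$ is the disjoint union of $R_i|B$ and $K|Z$. Shifting the odd or the even copies shows that each of these two unions is isomorphic to $(Y,Q)$. So there is a homeomorphism $\theta$ of $W$ with $\theta(R_1|W)=R_2|W$.

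Let $L$ be given by Lemma \ref{split} for $W$. Then $R_i=L\vee R_i|W$ for $i=1,2$, and the homeomorphism given by Lemma \ref{extend} carries $R_1$ onto $R_2$.
\end{proof}

The successor map $V$ need not extend to a homeomorphism. A small change of the order corrects this.

\begin{lemma}\label{proper}
For every positive function $\eps$, there are a minimal homeomorphism $V'$, two points $x_+,x_-$, and an $\eps$-small map $c$, such that the orbit relation of $V'$ is generated by $K$ and $(x_+,x_-)$, and $cV'=Vc$ almost everywhere.
\end{lemma}

\begin{proof}
We define indices $n_j$ and new orders $<_j$ on the tilings $K_{n_j}$, starting with $n_0=0$. Suppose that $<_j$ is defined. Choose nonempty clopen sets $U_j^-$ and $U_j^+$ of mesh less than $2^{-j}$, consisting respectively of first and of last points for $<_j$. Take $m\ge n_j$ such that every $K_m$-class meets both sets, and let $r_j$ bound the diameters of the $K_m$-classes.

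Take $n_{j+1}$ so large that each $K_{n_{j+1}}$-class contains at least two $K_m$-classes. Let $C_j$ be the union, over all the $K_{n_{j+1}}$-classes, of their first and last $K_m$-classes. By (\ref{transport}) we can also require (\ref{summable}) for $C_j$ and $r_j$.

To define $<_{j+1}$ on a $K_{n_{j+1}}$-class, list its $K_{n_j}$-classes in the original order, each one ordered by $<_j$. Then make two changes. In the first $K_m$-class, move to the front a $K_{n_j}$-class which starts in $U_j^-$. In the last $K_m$-class, move to the end a $K_{n_j}$-class which finishes in $U_j^+$.

Each new order extends the previous one. The sets of first points decrease to a single point $x_-$, and the sets of last points to a single point $x_+$. So the successor map of the new order, completed by $V'(x_+)=x_-$, is a homeomorphism: it is the Vershik map of \cite{HPS}. Its orbits are as stated, and they are dense.

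Let $c_j$ send the $i$-th point of each $K_{n_j}$-class for $<_j$ to its $i$-th point for the original order. Outside $C_j$ we have $c_{j+1}=c_j$, and on $C_j$ the map $c_{j+1}$ moves points by at most $r_j$. As in the proof of Lemma \ref{extend}, the sequence $(c_j)$ is almost everywhere eventually constant, and its limit $c$ is $\eps$-small. Since $c_jV'=Vc_j$ outside the last points for $<_j$, we get $cV'=Vc$ almost everywhere.
\end{proof}

\begin{proposition}\label{realize}
Suppose that $R$ has a coding. For every F\o lner filtration and every positive function $\eps$, there are a minimal homeomorphism $T$ whose orbit relation is $R$, and an $\eps$-small map $u$, such that $uT=Vu$ almost everywhere. In particular, $(X,G)$ is orbit equivalent to a $\ZZ$-action.
\end{proposition}

\begin{proof}
Take $V'$, $x_\pm$ and $c$ from Lemma \ref{proper}. The orbit relation $R'$ of $V'$ has a coding by Proposition \ref{coding}. By Lemma \ref{basic}, Proposition \ref{absorb} applies to $R$ and $R'$ with $B=\partial K\cup\{x_+,x_-\}$. It gives $h$ with $h(R)=R'$. Put $T=h^{-1}V'h$ and $u=c\circ h$, where $c$ and $h$ are taken small enough for $u$ to be $\eps$-small. For the last assertion, note that F\o lner filtrations exist by Lemma \ref{coarse}.
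\end{proof}

For almost every $x$ and all $y\in R[x]$, we then have
\begin{equation}\label{conj}
d_T(x,y)=d_V(u(x),u(y)),
\end{equation}
and $u$ carries the order of the $T$-orbit to the order of $K$.

\section{F\o lner filtrations with prescribed cocycles.}

\subsection{Filtrations which follow a measurable generator.}
In this subsection $\mu\in\M$ and the moderate functions $\varphi,\psi$ are fixed, and negligible sets are those of $\mu$. A {\it generator} is a Borel automorphism $S$ of an invariant conull set which has the same orbits as $G$. It preserves $\mu$ and orders each orbit like $\ZZ$. We denote by $\cost(S)$ the integral in (\ref{cost}).

A generator $S'$ is {\it $\eps$-close} to $S$ if $\cost(S')\le\cost(S)+\eps$, and the orders of $S$ and $S'$ agree on a set of measure at least $1-\eps$. The generator $S$ {\it follows} a relation with finite ordered classes if almost every class is an $S$-interval, carrying the order of $S$.

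A moderate function satisfies $\varphi(a+b)\le C(1+\varphi(a)+\varphi(b))$ for some constant $C$. So if $\cost(S)<\infty$, then $\varphi$ of any finite sum of functions $d(gx,S^igx)$ is integrable, and so is $\psi$ of any finite sum of functions $d_S(gx,g'x)$. Constants may be added to these sums.

We use the following matching theorem.

\begin{theorem}[Lyons and Nazarov \cite{LN}; see also \cite{CJKMST}]\label{matching}
Consider a locally finite bipartite Borel graph with sides $Y$ and $Z$, and a finite measure $\nu$ on $Y\sqcup Z$ preserved by the partial Borel bijections along its edges. Suppose that for some $c>1$, the set of neighbors of every Borel set $A\subseteq Y$ has measure at least $c\,\nu(A)$. Then there is a Borel matching which covers $\nu$-almost all of $Y$.
\end{theorem}

\begin{lemma}\label{rearrange}
Let $S$ be a generator of finite cost, let $r\ge1$ and $\eps>0$. There is $\delta>0$ with the following property. Let $F\subseteq R$ be a Borel equivalence relation whose classes have diameter at most $r$ and are linearly ordered in a Borel way. Let $A$ be the union of the classes which are not $S$-intervals with the order of $S$, and suppose that $\mu(A)<\delta$.

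Then one can choose a representative in each class, so that listing the classes in the $S$-order of their representatives defines a generator $S'$ which follows $F$ and is $\eps$-close to $S$.
\end{lemma}

\begin{proof}
Put $m=|B_r|$ and $H=2m^2$. Cut the $S$-orbits, in a Borel way, into blocks of length between $H$ and $2H$. Each block meets at least $2m$ classes, and each class meets at most $m$ blocks. Identify blocks and classes with their first points. Theorem \ref{matching}, with $c=2$, then assigns injectively to almost every block a class which meets it. Choose the representative of that class in the block, and represent every other class by its first point.

Consecutive representatives are at $d_S$-distance at most $4H$. So $S'$ is a generator, and
\begin{align*}
d(x,S'x)&\le f(x):=2r+\sum_{g\in B_r}\sum_{i=1}^{4H}d(gx,S^igx),\\
d_{S'}(x,sx)&\le f_s(x):=m+m\sum_{g,g'\in B_r}d_S(gx,g'sx).
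\end{align*}
The function $\varphi(f)+\sum_s\psi(f_s)$ is integrable and does not depend on $F$.

The two orders agree outside $A$. If neither $x$ nor $Sx$ is in $A$, then $S'x=Sx$. If the $S$-interval between $x$ and $sx$ misses $A$, then $d_{S'}(x,sx)=d_S(x,sx)$. For every $l$, the set where one of these conditions fails has measure at most
\[
2\delta+\sum_{s\in\Sigma}\big(\mu\{x:d_S(x,sx)>l\}+(2l+1)\delta\big).
\]
This is arbitrarily small when $l$ is large and then $\delta$ is small. The integrands of $\cost(S)$ and $\cost(S')$ agree outside this set, so we conclude by absolute continuity of the integral.
\end{proof}

\begin{lemma}\label{step}
Let $S$ be a generator of finite cost which follows an ordered tiling $E$, and let $\eps>0$. There are an ordered $\eps$-F\o lner tiling $E'$ extending $E$, and a generator which follows $E'$ and is $\eps$-close to $S$.
\end{lemma}

\begin{proof}
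Let $P$ be an ordered $\eps$-F\o lner tiling extending $E$, whose classes have diameter at most $r$. Let $\delta$ be given by Lemma \ref{rearrange} for $S$, $r$ and $\eps/2$.

Take a Borel set $Y$ of first points of $E$-classes, which meets almost every orbit and has very small measure. Cut the $S$-orbits just before the points of $Y$. By recurrence, the resulting intervals are almost surely finite, and they are unions of $E$-classes. Call such an interval {\it short} if its $d$-diameter is at most $M$. Let $A$ be the union of the $P$-classes which do not lie in a single short interval. Each $P$-class has finite $d_S$-diameter, so $\mu(A)<\delta$ when $\mu(Y)$ is small and then $M$ is large.

Apply Lemma \ref{rearrange} to the relation which equals $P$ on $A$ and $E$ elsewhere, and let $S_1$ be the resulting generator. For each short interval, merge all the classes of this relation whose representatives lie in it. Leave the other classes unchanged; they are $P$-classes. We obtain a Borel relation $F$ whose classes are $S_1$-intervals of diameter at most $M+2r$. Each of them is a union of $P$-classes, and contains its $E$-classes as intervals with their own order. We order $F$ by $S_1$.

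Next we approximate $F$ by a tiling. An $F$-class has the form $(x,g_2x,\dots,g_lx)$, and only finitely many shapes $\sigma=(e,g_2,\dots,g_l)$ occur. For each shape, choose a compact set $C_\sigma$ of first points which has nearly all the measure of the set of first points of that shape. The compact sets $gC_\sigma$, for $g\in\sigma$ and all $\sigma$, are pairwise disjoint. This remains true when each $C_\sigma$ is replaced by a small clopen neighborhood $N_\sigma$. For $x\in N_\sigma$, the ordered set $\sigma x$ is still a union of $P$-classes and contains its $E$-classes as ordered intervals, since these conditions are open.

Let the classes of $E'$ be these sets $\sigma x$ and the remaining $P$-classes. Then $E'$ is an ordered tiling which extends $E$ and contains $P$, so it is $\eps$-F\o lner. Its classes have diameter at most $M+2r$, and it agrees with $F$ outside a set of arbitrarily small measure. A second application of Lemma \ref{rearrange}, to $S_1$, $M+2r$ and $\eps/2$, finishes the proof.
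\end{proof}

\begin{proposition}\label{follow}
Let $S$ be a generator of finite cost and let $\eps>0$. There is a F\o lner filtration whose successor map $V$ is $\eps$-close to $S$.
\end{proposition}

\begin{proof}
Start from $S_0=S$ and the equality relation $K_0$. Lemma \ref{step} gives a F\o lner filtration $(K_n)$ and generators $S_n$, such that $S_n$ follows $K_n$ and $S_{n+1}$ is $2^{-n-1}\eps$-close to $S_n$. By Lemma \ref{basic}, for almost every $x$ and all large $n$ we have $V(x)=S_n(x)$ and $d_V(x,sx)=d_{S_n}(x,sx)$. Fatou's lemma gives $\cost(V)\le\cost(S)+\eps$. On a set of measure at least $1-\eps$ all the $S_n$ define the same order, and this is the order of $V$.
\end{proof}

\subsection{Filtrations controlled by a F\o lner sequence.}
We return to estimates valid for all invariant measures. The first lemma is a standard carving argument (compare \cite{OW,GMRS}).

\begin{lemma}\label{carve}
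Let $F\subseteq G$ be $\eps$-F\o lner. There is a tiling $P$ with $\|\partial P\|\le3\eps$, each class of which is contained in a set of the form $Fx$.
\end{lemma}

\begin{proof}
Let $D$ be a nonempty finite subset of an orbit. As $x$ ranges over that orbit, the numbers $|Fx\cap D|$ add up to $|F||D|$. The numbers of pairs $(y,s)$ with $y\in Fx\cap D$ and $sy\notin Fx$ add up to at most $\eps|F||D|$. So for some $x$, the set $Fx\cap D$ is nonempty and has at most $\eps|Fx\cap D|$ such pairs. Remove it from $D$ and repeat. This partitions $D$, and at most $2\eps|D|$ points have a neighbor in another piece.

Do this in each class of an $\eps$-F\o lner tiling, and apply (\ref{transport}).
\end{proof}

\begin{proposition}\label{uniform}
Let $F_n$ be $2^{-n}$-F\o lner. Let $(\lambda_n)$ be positive, nondecreasing and unbounded, with $\lambda_{n+1}\le\frac32\lambda_n$. There is a F\o lner filtration such that, for all large $n$:
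\begin{enumerate}
\item every $K_n$-class has at most $\lambda_n|F_n|$ points and diameter at most $\diam F_n+2\lambda_n$;
\item $\|\partial K_n\|\le12\lambda_n2^{-n}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P_m$ be given by Lemma \ref{carve} for $F_m$. Suppose that $E$ is an ordered tiling whose classes have diameter at most $r$, where $|B_{r+1}|\le\lambda_m$. Then the classes of $P_m^E$ have at most $\lambda_m|F_m|$ points and diameter at most $\diam F_m+2\lambda_m$. Every point of $\partial P_m^E$ lies within $r+1$ of $\partial P_m$, so
\begin{equation}\label{pullback}
\|\partial P_m^E\|\le3\lambda_m2^{-m}.
\end{equation}

We choose tilings $E_j$ and indices $1\le m_1<m_2<\cdots$. Let $E_1$ be any ordered $\frac12$-F\o lner tiling. Given $E_j$, whose classes have diameter at most $r_j$, take $m_j$ with $|B_{r_j+1}|\le\lambda_{m_j}$. By Lemma \ref{coarse}, there is an ordered $2^{-j-1}$-F\o lner tiling $E_{j+1}$ containing $P_{m_j}^{E_j}$, and hence $E_j$.

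For $m_j\le m<m_{j+1}$ put $P'_m=P_m^{E_j}$. Define
\[
K_n=\bigcap_{m\ge n}P'_m\quad\mbox{for } n\ge m_1,
\]
and let $K_n$ be equality for $n<m_1$. These relations increase with $n$.

Let $m_j\le n<m_{j+1}$. We have $P'_{m_{j+1}}\subseteq E_{j+2}\subseteq P'_m$ for all $m\ge m_{j+2}$. So only the terms with $m<m_{j+2}$ matter in the intersection, and $K_n$ is a tiling. It contains $E_j$, so it is $2^{-j}$-F\o lner. It is contained in $P'_n$, which gives (1). Finally, (\ref{pullback}) gives
\[
\|\partial K_n\|\le\sum_{m\ge n}3\lambda_m2^{-m}\le12\lambda_n2^{-n}.
\]
It only remains to order the $K_n$ successively.
\end{proof}

\section{Proof of the main theorems.}

In both theorems $R$ has a coding by Proposition \ref{coding}, so Proposition \ref{realize} is available.

\subsection{Proof of Theorem A}
\begin{proof}[Proof of Theorem A]
By Proposition \ref{follow}, there is a F\o lner filtration whose successor map $V$ is $\eps/2$-close to $S$. For $r\ge0$ put
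\[
f_r(x)=\sum_{s\in\Sigma}\ \max_{g,g'\in B_r}\psi(d_V(gx,g'sx)).
\]
Each $f_r$ is $\mu$-integrable. Choose a positive function $\eta$ with $\eta(1)\le\eps/2$ and $\sum_r\varphi(r)\eta(r)<\infty$, such that for $r\ge1$ the integral of $f_r$ over any set of measure at most $2\eta(r)$ is at most $2^{-r}$. Proposition \ref{realize} gives $T$ and an $\eta$-small map $u$.

Almost everywhere,
\[
d(x,Tx)\le d(x,u(x))+d(u(x),Vu(x))+d(u(Tx),Tx).
\]
Since $u$ and $T$ preserve $\mu$, the function $\varphi$ of each term on the right is integrable. So $\varphi(d(x,Tx))$ is integrable.

Fix $s\in\Sigma$, and let $Y_r$ be the set where $\max\{d(x,u(x)),d(sx,u(sx))\}=r$. By (\ref{conj}), $\psi(d_T(x,sx))\le f_r(x)$ on $Y_r$. Also $\mu(Y_r)\le2\eta(r)$ for $r\ge1$. Hence
\[
\int\psi(d_T(x,sx))\,d\mu\le\int f_0\,d\mu+\sum_{r\ge1}2^{-r}<\infty.
\]

Finally, there is a set of measure at least $1-\eps$ on which $u$ is the identity and the orders of $V$ and $S$ agree. On this set $T$ and $S$ define the same order, so they have the same first return map.
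\end{proof}

\subsection{Proof of Theorem B}
\begin{proof}[Proof of Theorem B]
Choose $(\lambda_n)$ as in Proposition \ref{uniform}, with $\lambda_n^3\le\omega_n$ for large $n$, and let $(K_n)$ be the resulting filtration. For large $n$, let $r_n$ be the largest integer such that $|B_{r_n+1}|\le\lambda_n$. Then $r_n\le\lambda_n$ and $r_n\to\infty$. So there is a positive function $\eps$ with $\eps(r_n+1)\le2^{-n}$ for all large $n$. Proposition \ref{realize} gives $T$ and an $\eps$-small map $u$.

Suppose that $u$ moves $x$ and $sx$ by at most $r_n$, and that $d(x,\partial K_n)>r_n+1$. Then $u(x)$ and $u(sx)$ lie in one $K_n$-class, so $d_T(x,sx)\le\lambda_n|F_n|$ by (\ref{conj}). The points for which these assumptions fail form a set of norm at most
\[
2\cdot2^{-n}+|B_{r_n+1}|\,\|\partial K_n\|\le(2+12\lambda_n^2)2^{-n}.
\]

Suppose next that $u$ moves $x$ and $Tx$ by at most $r_n$, and that $u(x)$ is not the last point of its $K_n$-class. Then $u(Tx)=Vu(x)$ lies in that class, so $d(x,Tx)\le\diam F_n+4\lambda_n$. Every class meets $\partial K_n$, so by (\ref{transport}) the set of last points has norm at most $\|\partial K_n\|$. These assumptions therefore fail on a set of norm at most $(2+12\lambda_n)2^{-n}$.

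For large $n$, these bounds imply those of the theorem.
\end{proof}

\begin{remark}
{\rm The hypothesis on $(X,G)$ is used only to obtain $h$ in Proposition \ref{realize}. Taking $h$ to be the identity, we see that both theorems hold for every free minimal Cantor action of $G$, if the orbits of $T$ and $G$ are only required to agree outside a null set.}
\end{remark}

We finish with the groups for which no hypothesis is needed.

\begin{corollary}
Let $(X,G)$ be a free minimal Cantor system, where $G$ is polycyclic or finitely generated and virtually nilpotent. Then $(X,G)$ is orbit equivalent to a $\ZZ$-action. Moreover, there is a minimal homeomorphism $T$ with the orbits of $G$ which has the following properties, uniformly in $\mu\in\M$.
\begin{enumerate}
\item The function $\log(1+d_T(x,sx))$ is in $L^p(\mu)$ for all $p<1$ and $s\in\Sigma$.
\item If $G$ has polynomial growth of degree $k$, then $d_T(x,sx)$ is in $L^p(\mu)$ for all $p<1/k$, and $d(x,Tx)$ is in $L^p(\mu)$ for all $p<1$.
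\item If $G$ is virtually abelian, then $T$ and the $G$-action have the same entropy for $\mu$. Hence they have the same topological entropy.
\end{enumerate}
\end{corollary}

\begin{proof}
The action has finite dimension, so the first assertion follows from Propositions \ref{coding} and \ref{realize}. We apply Theorem B with $\omega_n=n$.

A polycyclic group has $2^{-n}$-F\o lner sets with $\log|F_n|=O(2^n)$, by \cite{Pi}. This gives (1) in that case. If $|B_r|$ is comparable to $r^k$, the pigeonhole principle provides a $2^{-n}$-F\o lner ball $F_n$ of radius $O(2^n)$. This gives (2), which implies (1).

Under (2), both cocycles have finite Shannon entropy. Kerr and Li \cite{KL} proved that free probability measure preserving actions of finitely generated virtually abelian groups have the same entropy whenever they are orbit equivalent with such cocycles. This gives the first part of (3). The two actions have the same invariant measures, so the second part follows from the variational principle.
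\end{proof}

\end{document}
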